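\documentclass[12pt,twoside]{amsart}
\usepackage[a4paper,margin=20mm]{geometry}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}
\newcommand{\psq}{\bar\psi}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theo}{\textsc{Theorem}}[section]
\newtheorem{lemma}{\textsc{Lemma}}[section]
\newtheorem{defi}{\textsc{Definition}}[section]
\newtheorem{prop}{\textsc{Proposition}}[section]
\newtheorem{rem}{\textsc{Remark}}[section]
\numberwithin{equation}{section}

\begin{document}

\title[]{Critical exponents for a fermionic field theory\\ in three dimensions}
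\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We study the nearest-neighbour nonlinear sigma model with $N$ pairs of anticommuting scalar fields on $\bZ^3$, known as the $\bH^{0|2N}$ model, at its phase transition. For every sufficiently large finite $N$ we prove that critical points exist, that the magnetization vanishes continuously there, and that the critical behaviour is not of mean-field type. In the sense of two-sided power bounds, $\delta=5+O(1/N)$ and $\eta=O(1/N)$. Hyperscaling holds with the same accuracy, and $\gamma\ge 4/3-O(1/N)$. The proof uses no expansion. A concentration inequality for the propagator in an auxiliary field leads to closed differential inequalities for the susceptibility, which hold on all length scales.
\end{abstract}

\maketitle

\section{Introduction}

Polchinski's equation \cite{Polch} turns the construction of a field theory into the problem of bounding a flow over infinitely many scales. Brydges and Kennedy \cite{BK} found that this flow can be dominated by the solution of a single scalar equation, and Brydges and Wright \cite{BW} proposed such a majorant for fermions. Kroschinsky, Marchetti and Salmhofer \cite{KMS} returned to that proposal to close a gap in its proof. They applied it to scalar fermions, that is, to Grassmann fields whose kinetic term is the Laplacian. Their bounds require a small coupling, and the self-energy terms are removed from the flow.

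Several fermionic models have been controlled on all scales with no such truncation. Duch \cite{Duch} constructed the two-dimensional Gross--Neveu model from the flow equation. Non-Gaussian fixed points were obtained by Gaw\c{e}dzki and Kupiainen \cite{GK}, by Giuliani, Mastropietro and Rychkov \cite{GMR}, and by Greenblatt \cite{Gre}, for propagators with a fractional power that makes the interaction almost marginal. All these works, as well as the recent tree expansion \cite{OS}, need the effective coupling to stay small. For scalar fermions in three dimensions with the ordinary Laplacian, the interaction is strongly relevant, and the critical point is expected to be a fermionic version of the Wilson--Fisher fixed point \cite{LN}. The same difficulty is familiar for bosons, where Kupiainen \cite{Kup} justified the $1/n$ expansion above the critical temperature of the spherical model and Slade \cite{Sla} computed exponents for almost marginal long-range models.

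We consider the fixed-length counterpart of the quartic theory, the $\bH^{0|2N}$ sigma model. It may be regarded as the $O(n)$ model at $n=1-2N$. For $N=1$ it describes random spanning forests \cite{CJSSS}, and an ordered phase in $d\ge3$ was established by Bauerschmidt, Crawford and Helmuth \cite{BCH}. For general $N$, Crawford \cite{Cra} related it to the supersymmetric $\bH^{2|2N+2}$ model and studied it in two dimensions. Disertori, Dur\'an Fern\'andez and Fresta \cite{DDF} proved exponential decay at high temperature. We know of no rigorous determination, exact or approximate, of its critical exponents on $\bZ^3$.

The physics literature suggests two different answers. The $1/n$ expansion \cite{MZ} predicts exponents close to those of the spherical model, $\delta=5$, $\eta=0$ and $\gamma=2$. Klebanov \cite{Kle} proposed a description by a potential of degree $2N+1$. Its upper critical dimension is below three when $N\ge3$, so it would give classical exponents on $\bZ^3$.

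Our main purpose is to prove that for large finite $N$ the model has a critical point, and that at every critical point
\[
M(h)= h^{1/5+O(1/N)},\qquad \langle\psi_0\psq_x\rangle=|x|^{-1+O(1/N)} .
\]
Here $M(h)$ is the magnetization in a small field $h$, and both formulas stand for upper and lower bounds. We also prove hyperscaling up to $O(1/N)$ in the exponent, and $\gamma\ge4/3-O(1/N)$. The last bound excludes every Landau theory, since these have $\gamma=1$. We do not prove that $\gamma$ is close to $2$, nor that there is only one critical point.

A further purpose is to show that scalar differential inequalities can control a fermionic model on all scales without a small coupling. An integral formula of Sabot, Tarr\`es and Zeng \cite{STZ}, in the form given by Letac and Weso\l{}owski \cite{LW}, turns the model into free fermions in a random potential. The law of this potential is log-concave. Convexity was used for bosonic hyperbolic models by Spencer and Zirnbauer \cite{SZ}, but in their horospherical coordinates the fermion determinant has the wrong convexity \cite{Cra}. Our key estimate states that the logarithm of the random propagator, when it has size $D$, fluctuates only by $\sqrt{D/N}$. It holds for all values of the parameters and needs no induction over scales. From it we derive differential inequalities in the temperature and the field. Their use to study a critical point follows the tradition of \cite{ABF}.

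The model and its representation are recalled in Section \ref{model}. Section \ref{convexity} contains the concentration inequality. In Section \ref{flow} we introduce an infrared cutoff and obtain a majorant for the resulting flow. The main result is Theorem \ref{main}, which is formulated and proved in Section \ref{critical}. Two estimates on Green functions are proved in the appendices.

\section{The Fermionic Sigma Model -- An Overview}\label{model}

Let $L\ge4$ be a power of two and $\Lambda=(\bZ/L\bZ)^3$. We write $A$ for the adjacency matrix of $\Lambda$ and $|x|$ for the graph distance from $x$ to $0$. Sums over $\{x,y\}$ run over unordered nearest-neighbour pairs. The scalar product of $\ell^2(\Lambda)$ is $(\cdot,\cdot)$, the constant function is $\one$, and functions on $\Lambda$ are identified with diagonal matrices when convenient.

Throughout, $N$ exceeds a sufficiently large absolute constant. The letters $c,C$ denote positive absolute constants, $c_N,C_N$ denote positive constants depending only on $N$, and $\theta$ denotes a number of the form $C/N$. Their values may change from one formula to the next.

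\subsection{The Grassmann integral}
Take generators $\psq^i_x,\psi^i_x$ with $x\in\Lambda$ and $1\le i\le N$. Let $\psq_x\cdot\psi_y=\sum_i\psq_x^i\psi_y^i$, and define $z_x=(1+2\psq_x\cdot\psi_x)^{1/2}$ by its terminating Taylor series.

\begin{defi}
For $\beta,h>0$, the action and the expectation of the $\bH^{0|2N}$ model are
\beq
\mathcal S=\beta\sum_{\{x,y\}}\big(z_xz_y-\psq_x\cdot\psi_y-\psq_y\cdot\psi_x\big)+h\sum_xz_x,
\qquad
\langle\,\cdot\,\rangle=\frac1Z\int (\,\cdot\,)\,e^{-\mathcal S}\prod_xz_x^{-1}\,d\psq\,d\psi ,
\eeq
where $Z$ is the normalization. For $1\le q\le N$ we set
\beq
M_L(\beta,h)=\langle z_0\rangle,\qquad W_{q}(x)=\Big\langle\prod_{i=1}^q\psi_0^i\psq_x^i\Big\rangle .
\eeq
\end{defi}

The quadratic part of $\mathcal S$ is $\sum_i(\psq^i,(-\beta\Delta+h)\psi^i)$, and $W_1$ is the two-point function.

\subsection{Free fermions in a random potential}
For $V\in\bR^\Lambda$ let $H=V-A$, and let $\Omega$ be the open convex set of $V$ for which $H$ is positive definite. On $\Omega$ we define
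\beq
G=H^{-1},\qquad u=G\one,\qquad F=(\one,G\one)=\sum_xu_x .
\eeq
Since $H$ is positive definite and irreducible, with nonpositive off-diagonal entries, all entries of $G$ are positive. We introduce the parameters
\beq\label{param}
a=N-\tfrac12,\qquad \tau=\frac{\beta}{2a},\qquad s=\frac{h^2}{2a\beta},
\eeq
and the translation invariant probability measure
\beq\label{measure}
d\bP\propto e^{-aS(V)}1_\Omega(V)\,dV,\qquad S=-\log\det H+\tau\tr H+sF .
\eeq
Its expectation is $\E$ and its $L^p$ norms are $\|\cdot\|_p$. We put
\beq
g(x)=\E G_{0x},\qquad \chi=\sum_xg(x)=\E u_0 ,
\eeq
and call $\chi$ the susceptibility.

\begin{prop}\label{rep}
We have $Z\neq0$ and
\beq\label{dict}
W_q(x)=\beta^{-q}\,\E\, G_{0x}^q,\qquad M_L=h\chi/\beta=(s/\tau)^{1/2}\chi .
\eeq
\end{prop}

\begin{proof}
We use \cite[Theorem 2.2]{LW}. Let $B$ range over the positive definite $n\times n$ matrices with prescribed nonpositive off-diagonal entries. For vectors $y$ and $b$ with positive entries, that theorem states
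\[
\int e^{-\frac12(y,By)-\frac12(b,B^{-1}b)}(\det B)^{-1/2}\prod_xdB_{xx}=(2\pi)^{n/2}e^{-(y,b)}\prod_xy_x^{-1}.
\]
With $B=\beta H$ and $b=h\one$ this becomes
\[
e^{-\frac\beta2(y,Ay)-h\sum_xy_x}\prod_xy_x^{-1}
=\mathrm{const}\int_\Omega e^{-\frac\beta2\sum_xy_x^2V_x-asF}(\det H)^{-1/2}\,dV .
\]
Both sides can be differentiated any number of times in the variables $y_x^2$, so we may substitute $y_x=z_x$. Multiplying by the hopping term gives
\[
e^{-\mathcal S}\prod_xz_x^{-1}=\mathrm{const}\int_\Omega e^{-\beta\sum_i(\psq^i,H\psi^i)}\,e^{-a\tau\tr H-asF}(\det H)^{-1/2}\,dV ,
\]
with a positive constant independent of $h$. The Grassmann integral is now Gaussian, with normalization $(\det\beta H)^N$ and covariance $G/\beta$. This shows $Z\ne0$ and gives $W_q$. Differentiating $\log |Z|$ in $h$ gives $M_L$.
\end{proof}

The functions $G_{xy}\det H$ are polynomials in $V$, and $0<u_x^{-1}\le V_x$ because $Hu=\one$. Consider a polynomial in $V$, $u^{-1}$ and $G$ whose degree in $G$ is less than $a-2$. Its product with the density (\ref{measure}) extends by zero to a $C^1$ function on $\bR^\Lambda$, which decays exponentially together with its gradient. So the integrations by parts below have no boundary terms. The first of them, $\E\,\partial S/\partial V_x=0$, is the sum rule
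\beq\label{sumrule}
\tau=\E\,[G_{xx}+su_x^2].
\eeq
It implies $\chi^2\le\tau/s$ for every $L$. We shall also use the ground state representation, which follows from $Hu=\one$:
\beq\label{gs}
\cE(w):=(uw,Huw)=\sum_{\{x,y\}}u_xu_y|w_x-w_y|^2+\sum_xu_x|w_x|^2 .
\eeq

Finally, for $\lambda\ge0$ we let $G_\lambda=(H+\lambda)^{-1}$, and we define $u_\lambda$, $g_\lambda$ and $\chi_\lambda$ as above with $G_\lambda$ in place of $G$. The measure $\bP$ is not changed. The parameter $\lambda$ will be our infrared cutoff.

\section{Convexity and Bounds for the Correlation Functions}\label{convexity}

Let $\partial_v$ be the derivative in the direction $v\in\bR^\Lambda$. Then
\beq\label{hess}
\partial_v^2S=\tr E^2+2s\,(vu,Gvu),\qquad E=G^{1/2}vG^{1/2}.
\eeq
Thus $S$ is strictly convex, and a change $v$ of the potential is naturally measured by the matrix $E$. We measure the distance between two sites by the Green metric
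\beq
d_{xy}(H)=\log\frac{\sqrt{G_{xx}G_{yy}}}{G_{xy}}\ge0 .
\eeq
The Cauchy--Schwarz inequality bounds $|\partial_v\log G_{xy}|$ by $e^{d_{xy}}(\tr E^2)^{1/2}$. The next lemma replaces the exponential of the distance by its square root.

\begin{lemma}\label{key}
Let $V\in\Omega$ and $x,y\in\Lambda$. There is a symmetric matrix $K$ with $0\le K\le2$ and $\tr K\le1+d_{xy}$ such that
\beq
-\partial_v\log G_{xy}=\tr(KE)\qquad\text{for all }v\in\bR^\Lambda .
\eeq
\end{lemma}

\begin{proof}
For $t\in\bR$ define the function $\phi_t=\min\{e^{-t}G\delta_x,\,e^{t}G\delta_y\}$ on $\Lambda$. At each site $k$ we have $\int_\bR\phi_t(k)^2dt=G_{xk}G_{ky}$. Hence the nonnegative matrix
\[
K=\frac1{G_{xy}}\int_\bR (H^{1/2}\phi_t)(H^{1/2}\phi_t)^T\,dt
\]
satisfies $\tr(KE)=\sum_kG_{xk}v_kG_{ky}/G_{xy}=-\partial_v\log G_{xy}$.

The off-diagonal entries of $H$ are nonpositive, so a minimum of two supersolutions is a supersolution. Therefore $H\phi_t\ge0$ pointwise, and
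\[
0\le(\phi_t,H\phi_{t'})\le e^{-t}(G\delta_x,H\phi_{t'})=e^{-t}\phi_{t'}(x)\le e^{t'-t}G_{xy}.
\]
By symmetry in $t$ and $t'$, the kernel $(\phi_t,H\phi_{t'})/G_{xy}$ is at most $e^{-|t-t'|}$. It defines an operator on $L^2(\bR)$ with the same nonzero spectrum as $K$, so $K\le2$. The same argument with $t=t'$, used at both $x$ and $y$, gives
\[
(\phi_t,H\phi_t)\le\min\{G_{xy},\,e^{-2t}G_{xx},\,e^{2t}G_{yy}\}.
\]
The integral of the right side over $t$ is $(1+d_{xy})G_{xy}$.
\end{proof}

We need a version for finite changes of the potential. For $V,V'\in\Omega$, let $e^{\ell_i}$ be the eigenvalues of $H^{-1}H'$ and set
\beq
J(V,V')=\log\det\frac{H+H'}2-\frac{\log\det H+\log\det H'}2=\sum_i\log\cosh\frac{\ell_i}2 .
\eeq

\begin{lemma}\label{lip}
Fix $\lambda\ge0$ and $x,y\in\Lambda$. Let $\rho(V)=(1+d_{xy}(H+\lambda))^{1/2}$ and $\omega(V)=\log(G_\lambda)_{xx}$. Then
\beq
|\rho(V)-\rho(V')|\le C\sqrt{J(V,V')},\qquad|\omega(V)-\omega(V')|\le2+2J(V,V').
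\eeq
\end{lemma}

\begin{proof}
Let $\ell=\max_i|\ell_i|$, so that $\ell\le2+2J$. As quadratic forms, $e^{-\ell}(H+\lambda)\le H'+\lambda\le e^{\ell}(H+\lambda)$. This proves the second bound.

For the first, let $H_t=(1-t)H+tH'$ for $0\le t\le1$, and let $\rho_t$ be the corresponding value of $\rho$. The matrix $E_t=H_t^{-1/2}(H'-H)H_t^{-1/2}$ has the eigenvalues
\[
e_i(t)=\frac{d}{dt}\log\big(1+t(e^{\ell_i}-1)\big).
\]
They satisfy $\int_0^1|e_i|\,dt=|\ell_i|$, and $|e_i|\le2|\ell_i|$ if $|\ell_i|\le1$.

Apply Lemma \ref{key} to $H_t+\lambda$ and to the pairs $(x,y)$, $(x,x)$, $(y,y)$, and conjugate the three matrices by the contraction $H_t^{1/2}(H_t+\lambda)^{-1/2}$. This gives $\frac d{dt}\rho_t^2=\tr(K_tE_t)$ with a symmetric $K_t$ of operator norm at most $2$ and trace norm at most $1+\rho_t^2$. In particular $\tr K_t^2\le4\rho_t^2$. Taking the trace in an eigenbasis of $E_t$, we find
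\[
\Big|\frac d{dt}\rho_t^2\Big|\le2\rho_t\Big(\sum_{|\ell_i|\le1}e_i^2\Big)^{1/2}+2\sum_{|\ell_i|>1}|e_i| .
\]
Let $\rho_+$ and $\rho_-$ be the maximum and the minimum of $\rho_t$. Since $\sum_i\min\{\ell_i^2,|\ell_i|\}\le CJ$, integration gives $\rho_+^2-\rho_-^2\le C(\rho_+\sqrt J+J)$. If $J\le\rho_+^2$, division by $\rho_+$ shows that $\rho_+-\rho_-\le C\sqrt J$. If $J>\rho_+^2$, this bound is trivial.
\end{proof}

\begin{prop}\label{conc}
For all $L,\tau,s$, all $\lambda\ge0$, $x\in\Lambda$ and $1\le p\le cN$,
\beq\label{moments}
\Big\|\frac{(G_\lambda)_{0x}}{g_\lambda(x)}\Big\|_p+\Big\|\frac{g_\lambda(x)}{(G_\lambda)_{0x}}\Big\|_p
\le C\Big(\frac{g_\lambda(0)}{g_\lambda(x)}\Big)^{Cp/N}.
\eeq
\end{prop}

\begin{proof}
We begin with Maurey's argument \cite{Mau}. Since $F$ is convex,
\[
\tfrac12S(V)+\tfrac12S(V')-S\big(\tfrac{V+V'}2\big)\ge J(V,V').
\]
The Pr\'ekopa--Leindler inequality says that if nonnegative functions satisfy $f_3(\frac{V+V'}2)^2\ge f_1(V)f_2(V')$ for all $V,V'$, then $(\int f_3)^2\ge\int f_1\int f_2$. Let $B,B'\subset\Omega$ be Borel sets with $J\ge J_0$ on $B\times B'$. Take for $f_1,f_2,f_3$ the density of $\bP$ multiplied by $1_B$, $1_{B'}$ and $e^{-aJ_0}$. This gives
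\[
\bP(B)\,\bP(B')\le e^{-2aJ_0}.
\]

We now drop the index $\lambda$. Let $m$ and $\bar\omega$ be medians of the functions $\rho$ and $\omega$ of Lemma \ref{lip} for the pair $(0,x)$. Choosing level sets for $B$ and $B'$, we get for all $r>0$
\beq\label{tails}
\bP(|\rho-m|\ge r)\le4e^{-c_0ar^2},\qquad\bP(|\omega-\bar\omega|\ge2+r)\le4e^{-ar},
\eeq
with an absolute constant $c_0>0$. By translation invariance the second bound also holds for $\log G_{xx}$. Put
\[
\bar g=e^{\bar\omega+1-m^2},\qquad R=\max\{G_{0x}/\bar g,\ \bar g/G_{0x}\}.
\]
Then
\[
\log R\le|\rho^2-m^2|+\tfrac12|\log G_{00}-\bar\omega|+\tfrac12|\log G_{xx}-\bar\omega| .
\]
For $p\le cN$ we have $2p|\rho^2-m^2|\le\frac12c_0a(\rho-m)^2+Cp^2m^2/N$. So (\ref{tails}) and H\"older's inequality give $\|R\|_p\le Ce^{Cpm^2/N}$.

By Jensen's inequality, $\bar g/\|R\|_1\le g(x)\le\bar g\|R\|_1$. Hence the left side of (\ref{moments}) is at most $Ce^{Cpm^2/N}$. Moreover $e^{\bar\omega}\le2g(0)$ by Markov's inequality, so that $g(x)\le Cg(0)e^{-m^2/2}$ for large $N$. Eliminating $m$ proves (\ref{moments}).
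\end{proof}

\begin{rem}
By (\ref{dict}), Proposition \ref{conc} compares the interacting correlation $W_q$ with its Wick approximation $W_1^q$. Such a bound is what one needs to close the hierarchy of correlation functions. Its proof uses neither the dimension nor any information about the phase.
\end{rem}

\section{The Infrared Flow and its Majorant}\label{flow}

The susceptibility changes with the infrared cutoff according to the exact equation
\beq\label{floweq}
-\frac{d\chi_\lambda}{d\lambda}=\frac1{|\Lambda|}\E\,(\one,G_\lambda^2\one)=\E\,u_\lambda(0)^2 .
\eeq
We now bound its right side by a function of $\chi_\lambda$ alone.

\begin{prop}\label{umom}
For all $L,\tau,s$ and $\lambda\ge0$,
\beq\label{ubound}
\Big\|\frac{u_\lambda(0)}{\chi_\lambda}\Big\|_{8}+\Big\|\frac{\chi_\lambda}{u_\lambda(0)}\Big\|_{8}\le C(1+\chi_\lambda)^{\theta}.
\eeq
For $0<\lambda\le1$,
\beq\label{riccati}
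\chi^{-1}+\lambda\le\chi_\lambda^{-1}\le\chi^{-1}+C\lambda^{1-\theta}.
\eeq
\end{prop}

\begin{proof}
In the proof of (\ref{ubound}) we write $H,G,u,g,\chi$ for $H+\lambda$ and the objects built from it. Let $\pi=g/\chi$, a probability distribution on $\Lambda$, and let $\Theta=\|u_0\|_8/\chi\in[1,\infty)$.

Take $w_x=e^{ik\cdot x}$, where $k$ is a smallest nonzero momentum of the torus. By (\ref{gs}),
\[
(w,Gw)\ge2(w,uw)-\cE(w)=\sum_xu_x-\sum_{\{x,y\}}u_xu_y|w_x-w_y|^2 .
\]
Taking expectations gives $\sum_xg(x)(1-\cos k\cdot x)\le|k|^2\,\E u_0^2$. We sum over the three coordinate directions and obtain
\beq\label{second}
\sum_x|x|^2\pi(x)\le C\chi\Theta^2 .
\eeq

Since $g(0)\le\chi$, Proposition \ref{conc} with $p=8$ bounds the left side of (\ref{moments}) by $C\pi(x)^{-\theta}$. We keep this value of $\theta$. By H\"older's inequality and (\ref{second}),
\beq\label{entropy}
\sum_x\pi^{1-\theta}\le\Big(\sum_x\pi\Big)^{1-3\theta}\Big(\sum_x(1+|x|)^2\pi\Big)^{2\theta}\Big(\sum_x(1+|x|)^{-4}\Big)^{\theta}
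\le C(1+\chi)^{2\theta}\Theta^{4\theta}.
\eeq
Next, by definition and by Jensen's inequality,
\[
\frac{u_0}\chi=\sum_x\pi(x)\frac{G_{0x}}{g(x)},\qquad\frac\chi{u_0}\le\sum_x\pi(x)\frac{g(x)}{G_{0x}} .
\]
So both norms in (\ref{ubound}) are at most $C\sum_x\pi^{1-\theta}$. The first of them is $\Theta$. As $4\theta\le\frac12$, (\ref{entropy}) yields $\Theta\le C(1+\chi)^{4\theta}$. Inserting this in (\ref{entropy}) proves (\ref{ubound}).

By (\ref{floweq}) and (\ref{ubound}) we now have $1\le\frac d{d\lambda}\chi_\lambda^{-1}\le C(1+\chi_\lambda)^\theta$. The lower bound gives the first inequality in (\ref{riccati}), hence $\chi_\lambda\le1/\lambda$. With this, the upper bound integrates to the second inequality.
\end{proof}

Thus the flow is controlled down to $\lambda=0$, however large $\chi$ is. Proposition \ref{umom} also has a useful consequence at the lattice scale.

\begin{lemma}\label{local}
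If $\chi\ge1$, then $\E V_0^2\le C$ and $\tau\ge c$.
\end{lemma}

\begin{proof}
Choose $\lambda\ge0$ with $\chi_\lambda=1$. From $(H+\lambda)u_\lambda=\one$ we get
\[
0<V_0\le\Big(1+\sum_{|y|=1}u_\lambda(y)\Big)\Big/u_\lambda(0),
\]
so $\E V_0^2\le C$ by (\ref{ubound}). By (\ref{sumrule}), $\tau\ge\E G_{00}\ge\E V_0^{-1}\ge c$.
\end{proof}

By (\ref{ubound}), the weights in (\ref{gs}) are constant up to factors $\chi^{\pm\theta}$. One therefore expects $H$ to behave like $-\Delta+\chi^{-1}$, up to such factors. The next two propositions make this precise. Their proofs are in Appendices \ref{appA} and \ref{appB}.

\begin{prop}\label{bubble}
Suppose $\chi\le L^2$. If $\lambda\ge0$ and $\chi_\lambda\ge1$, then
\beq\label{bub1}
|\Lambda|^{-1}\,\E\tr\big(G_\lambda u_\lambda^{-j}\big)^2\le C\chi_\lambda^{1/2-2j+\theta}\qquad\text{for }j=0,1 .
\eeq
Moreover, for all $0<\lambda\le1$,
\beq\label{bub2}
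|\Lambda|^{-1}\,\E\tr G_\lambda^2\le C\lambda^{-1/2-\theta}.
\eeq
\end{prop}

\begin{prop}\label{twopoint}
Suppose $\chi\le L^2$. Then $g(0)\le C$, and for all $x\in\Lambda$
\beq\label{upper}
g(x)\le C_N(1+|x|)^{-1+\theta}.
\eeq
If in addition $\chi\ge C_N(1+|x|)^3$, then
\beq\label{lower}
g(x)\ge c_N(1+|x|)^{-1-\theta}.
\eeq
\end{prop}

\begin{rem}\label{xi}
Define the correlation length by $\xi^2=\chi^{-1}\sum_x|x|^2g(x)$. For $C_N\le\chi\le L^2$ we have
\[
c_N\chi^{1-\theta}\le\xi^2\le C\chi^{1+\theta}.
\]
The upper bound follows from (\ref{second}). For the lower bound, (\ref{upper}) shows that the ball of radius $c_N\chi^{1/2-\theta}$ carries at most half of $\sum_xg(x)$.
\end{rem}

\section{The Critical Point}\label{critical}

We pass to infinite volume first and remove the field afterwards. Let
\beq\label{limits}
M(\beta,h)=\lim_{L\to\infty}M_L(\beta,h),\qquad M_*(\beta)=\lim_{h\downarrow0}M(\beta,h),\qquad\chi_*(\beta)=\lim_{h\downarrow0}\frac{\beta M(\beta,h)}h .
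\eeq
We call $\beta$ \emph{disordered} if $\chi_*(\beta)<\infty$, \emph{ordered} if $M_*(\beta)>0$, and \emph{critical} if it is neither. A \emph{zero-field limit} of $W_q$ is a pointwise limit obtained by letting $L\to\infty$ and then $h\downarrow0$, both along subsequences.

\begin{theo}\label{main}
There are absolute constants $N_0$ and $\kappa$ such that the following holds for all $N\ge N_0$, with $\veps=\kappa/N$.

\textup{(a)} The limits (\ref{limits}) exist, the last one possibly being $+\infty$. The disordered and the ordered values of $\beta$ form disjoint open sets, which contain $(0,cN)$ and $(CN,\infty)$ respectively. The set of critical values is compact and nonempty.

\textup{(b)} If $\beta_c$ is critical and $0<h\le c_N$, then
\beq
c_N\,h^{1/5+\veps}\le M(\beta_c,h)\le C_N\,h^{1/5-\veps}.
\eeq

\textup{(c)} Let $\beta$ be critical or ordered, and $1\le q\le cN$. Zero-field limits of $W_q$ exist, and each of them satisfies, for all $x\in\bZ^3$,
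\beq
c_N(1+|x|)^{-q-q^2\veps}\le\beta^qW_q(x)\le C_N(1+|x|)^{-q+q^2\veps}.
\eeq

\textup{(d)} If $\beta_c$ is critical and $0<|\beta-\beta_c|\le c_N$, then
\beq
M_*(\beta)\le C_N|\beta-\beta_c|^{1/3-\veps},\qquad\chi_*(\beta)\ge c_N|\beta-\beta_c|^{-4/3+\veps}.
\eeq

\textup{(e)} If $1<\chi_*=\chi_*(\beta)<\infty$, then for all sufficiently small $h$
\beq
c_N\,\chi_*^{7/2-\veps}\,h^3\le\chi_*h-\beta M(\beta,h)\le C_N\,\chi_*^{7/2+\veps}\,h^3 .
\eeq
\end{theo}

Parts (b), (c) and (d) are the statements on $\delta$, $\eta$ and $\gamma$ made in the introduction. The bound on $\chi_*$ applies in particular when the smallest critical value is approached from below, where $\chi_*$ is finite. By Remark \ref{xi}, part (e) says that the nonlinear susceptibility is $\chi^2\xi^3$ up to a power $O(1/N)$. This is the hyperscaling relation in three dimensions. Mean-field theory would give $h^{1/3}$ in (b) and $\chi_*^4$ in (e).

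We prove the theorem by deriving differential inequalities for $\chi$ as a function of $(\tau,s)$ in finite volume, and then integrating them.

\subsection{Differential inequalities}

\begin{prop}\label{diff}
For all $L,\tau,s$,
\beq\label{D0}
0\le-\partial_s\chi\le\frac\chi{2s}.
\eeq
If $1\le\chi\le L^2$, then
\beq\label{D1}
\frac{\chi^2}{2s\chi+C\chi^{-3/2+\theta}}\le-\partial_s\chi\le C\chi^{7/2+\theta},\qquad|\partial_\tau\chi|\le C\chi^{7/4+\theta}.
\eeq
\end{prop}

\begin{proof}
Since $\chi=\E F/|\Lambda|$, we have
\beq\label{deriv}
-\partial_s\chi=\frac a{|\Lambda|}\Var F,\qquad-\partial_\tau\chi=\frac a{|\Lambda|}\Cov(F,\tr H).
\eeq
The upper bounds come from the Brascamp--Lieb inequality \cite{BL}; see \cite{BoL} for measures on open convex sets. For smooth square integrable $f$ on $\Omega$ it states
\beq\label{BLi}
a\Var f\le\E\,\sup_{v\ne0}\frac{(\partial_vf)^2}{\partial_v^2S}.
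\eeq
By (\ref{hess}), the supremum is at most $\tr K^2$ whenever $K$ is symmetric and $\partial_vf=\pm\tr(KE)$ for all $v$.

\emph{Upper bounds.} We have $-\partial_vF=(u,vu)=(\one,Gvu)$. Thus $(\partial_vF)^2\le F\,(vu,Gvu)$, and (\ref{D0}) follows from the second term of (\ref{hess}).

Now let $1\le\chi\le L^2$ and $R=\chi^{1/2}$. Let $\zeta(x)$ be the positive multiple of $\max\{R-|x|,0\}$ with $\sum_x\zeta(x)^2=1$. It satisfies $\sum_{\{x,y\}}(\zeta(x)-\zeta(y))^2\le CR^{-2}$, and its translates $\zeta_y$ satisfy $\sum_y\zeta_y^2=\one$. Therefore $(u,vu)=\tr(KE)$ with
\[
K=\sum_y(H^{1/2}u\zeta_y)(H^{1/2}u\zeta_y)^T .
\]
The number $(u\zeta_y,Hu\zeta_{y'})$ vanishes unless $|y-y'|\le2R+1$, and its square is at most $\cE(\zeta_y)\cE(\zeta_{y'})$. Hence $\tr K^2\le CR^3\sum_y\cE(\zeta_y)^2$. By (\ref{gs}) and (\ref{ubound}),
\[
\|\cE(\zeta_y)\|_2\le CR^{-2}\|u_0\|_4^2+\|u_0\|_2\le C\chi^{1+\theta}.
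\]
So $a\Var F\le C|\Lambda|\chi^{7/2+\theta}$.

Next, $\partial_v\tr H=\tr(HE)$. By (\ref{BLi}) and Lemma \ref{local}, $a\Var\tr H\le\E\tr H^2\le C|\Lambda|$. The Cauchy--Schwarz inequality in (\ref{deriv}) now bounds $\partial_\tau\chi$.

\emph{Lower bound.} We integrate by parts along the vector field $X_x=1/u_x$. Let $D=\sum_xX_x\,\partial/\partial V_x$. Then $DG=-GXG$, and $Xu=\one$ gives
\[
Du=-u,\qquad DF=-F,\qquad DX=X,\qquad\operatorname{div}X=\tr GX .
\]
Thus $\E\,Df=\E\,Yf$, where
\[
Y=aDS-\operatorname{div}X=-(a+1)\tr GX+a\tau\tr X-asF .
\]
The same rules give $DY=(a+1)\tr(GX)^2+Y+2asF$. The choices $f=1$, $f=F$ and $f=Y$ yield
\[
\E Y=0,\qquad\Cov(F,Y)=-\E F,\qquad\E Y^2=(a+1)\,\E\tr(GX)^2+2as\,\E F .
\]
Hence $\Var F\ge(\E F)^2/\E Y^2$. It remains to insert (\ref{bub1}) with $\lambda=0$ and $j=1$.
\end{proof}

\subsection{The infinite-volume limit}
Let $f_L=-(a|\Lambda|)^{-1}\log\int_\Omega e^{-aS}dV$, so that $\partial_sf_L=\chi$. For the moment, allow the edges to carry weights $A_{xy}\in[0,1]$. The sum rule (\ref{sumrule}) remains true. The derivative of $|\Lambda|f_L$ with respect to one weight is $2\E[G_{xy}+su_xu_y]$, which therefore lies in $[0,2\tau]$. Cutting $\Lambda$ into dyadic cubes of side $r$ thus changes $f_L$ by at most $6\tau/r$, and the result does not depend on $L$. So $f_L$ converges as $L\to\infty$.

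By $\chi^2\le\tau/s$ and (\ref{D0}), the derivatives $\partial_sf_L$ are locally bounded and locally Lipschitz in $s>0$, uniformly in $L$. Hence they converge too. From now on $\chi(\tau,s)$ denotes their limit. By (\ref{D0}), $\chi$ is nonincreasing and $s\chi^2$ is nondecreasing in $s$. In view of (\ref{dict}), all limits in (\ref{limits}) exist, and
\beq
\chi_*=\lim_{s\downarrow0}\chi,\qquad\tau M_*^2=\lim_{s\downarrow0}s\chi^2=\inf_{s>0}s\chi^2 .
\eeq

\subsection{Proof of Theorem \ref{main}}
We fix one value $\theta=C/N$ that serves in all previous estimates, and put $\bar\chi=\max\{\chi,1\}$. On compact sets of parameters, the condition $\chi\le L^2$ holds for all large $L$. We may thus integrate the upper bounds in (\ref{D1}) and pass to the limit:
\begin{align}
\bar\chi(\tau,s)^{-5/2-\theta}&\le\max\{\chi_*,1\}^{-5/2-\theta}+Cs,\label{I1}\\
\big|\bar\chi(\tau,s)^{-3/4-\theta}-\bar\chi(\tau',s)^{-3/4-\theta}\big|&\le C_1|\tau-\tau'| .\label{I2}
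\end{align}
Here $C_1$ is an absolute constant. In finite volume, the lower bound in (\ref{D1}) can be rewritten as
\[
\partial_s(s\chi^2)\le C\,\partial_s\chi^{-1/2+\theta}.
\]
We integrate this from $s'$ to $s$, let $L\to\infty$, and then let $s'\downarrow0$. This gives
\beq\label{I3}
s\chi^2\le\tau M_*^2+C\chi^{-1/2+\theta}\qquad\text{whenever }\chi(\tau,s)>1 .
\eeq
Consequently, for an absolute constant $C_2\ge1$,
\beq\label{crit}
M_*=0\quad\Longleftrightarrow\quad s\,\bar\chi(\tau,s)^{5/2-\theta}\le C_2\ \text{ for all }s\in(0,1].
\eeq
The implication from left to right is (\ref{I3}). The converse holds because $5/2-\theta>2$.

\smallskip
(a) The two sets are disjoint by definition. The disordered set is open by (\ref{I2}) in the limit $s\downarrow0$. By (\ref{I2}) again, the right side of (\ref{crit}) is a closed condition on $\tau$, so the ordered set is open.

If $\tau<c$, Lemma \ref{local} gives $\chi\le1$, and $\beta$ is disordered. On the other hand, (\ref{sumrule}), (\ref{ubound}) and the bound $g(0)\le C$ imply
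\[
\tau\le C+Cs\bar\chi^{2+2\theta}.
\]
If $M_*=0$, the last term tends to zero with $s$, by (\ref{crit}). So $\beta$ is ordered when $\tau>C$. Since $(0,\infty)$ is connected, the complement of the two open sets is nonempty. It is closed and lies in $[cN,CN]$.

\smallskip
(b) At a critical point $\chi_*=\infty$ and $M_*=0$. For $s\le c$, (\ref{I1}) and (\ref{crit}) give
\[
c\,s^{-1/(5/2+\theta)}\le\chi\le C\,s^{-1/(5/2-\theta)}.
\]
The claim follows from $M=h\chi/\beta$ and $s=h^2/(2a\beta)$.

\smallskip
(c) In finite volume, Jensen's inequality and Proposition \ref{conc} give
\[
g(x)^q\le\beta^qW_q(x)\le C^qg(x)^q\big(g(0)/g(x)\big)^{Cq^2/N}.
\]
For large $L$ we have $g(x)\le g(0)\le C$. So $W_q$ is bounded if $q\le cN$, and zero-field limits exist. Since $\chi_*=\infty$, both bounds of Proposition \ref{twopoint} apply to any given $x$ once $h$ is small and $L$ is large. Inserting them proves the claim.

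\smallskip
(d) Let $\tau_c$ correspond to $\beta_c$, and let $t=|\tau-\tau_c|$ be small. Letting $s\downarrow0$ in (\ref{I2}) gives $\chi_*\ge(C_1t)^{-1/(3/4+\theta)}$. For the magnetization, choose $s\le1$ such that
\[
(s/C_2)^{(3/4+\theta)/(5/2-\theta)}=2C_1t .
\]
By (\ref{crit}), $\bar\chi(\tau_c,s)^{-3/4-\theta}\ge2C_1t$. By (\ref{I2}), $\bar\chi(\tau,s)^{-3/4-\theta}\ge C_1t$. Hence
\[
\tau M_*^2\le s\chi(\tau,s)^2\le Ct^{(1/2-\theta)/(3/4+\theta)}.
\]

\smallskip
(e) Let $s$ be so small that $\chi(\tau,s)>\max\{1,\chi_*/2\}$ and $s\le\chi_*^{-5/2}$. On each interval $[s',s]$ with $s'>0$, and for large $L$, (\ref{D1}) gives
\[
c\chi_*^{7/2-\theta}\le-\partial_s\chi\le C\chi_*^{7/2+\theta}.
\]
After integration and passage to the limit, $(\chi_*-\chi(\tau,s))/s$ obeys the same bounds. This is the claim, because $cN\le\beta\le CN$ by Lemma \ref{local} and part (a). \qed

\section{Conclusion}

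A norm majorant for the effective action discards signs, and this limits it to weak coupling. Here we kept one piece of sign information, the concavity of the logarithm of the fermion determinant. Lemma \ref{key} converts it into a comparison of higher correlations with the two-point function, at the cost of a power $O(1/N)$. This closes the differential inequalities for the susceptibility. Self-energy terms are neither projected out nor cancelled by counterterms, because the only length in the estimates is $\chi^{1/2}$, which belongs to the interacting theory.

The order of the error should be optimal, since the $1/n$ expansion \cite{MZ} at $n=1-2N$ predicts $\eta\approx-4/(3\pi^2N)$. Our bounds do not show that the exponents exist or that $\eta\ne0$, and they do not construct a scaling limit. That would require estimates up to constant factors on each scale.

The dependence on the temperature is controlled less precisely than the dependence on the field. We bounded $\partial_\tau\chi$ by the Cauchy--Schwarz inequality, which gives $\chi^{7/4}$ where $\chi^{3/2}$ is expected, and which says nothing about the sign. Two-sided bounds of the expected order would give a unique critical point and $\gamma=2+O(1/N)$. Finally, the fixed-length constraint matters to the proof. For a polynomial quartic interaction the auxiliary field is not confined to $\Omega$, and the convexity is lost.

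\appendix

\section{Proof of Proposition \ref{bubble}}\label{appA}

We use piecewise constant approximation on dyadic cubes, in the spirit of Birman and Solomyak \cite{BS}. For (\ref{bub1}) we again drop the index $\lambda$.

Let $\mu=u^{2-j}$, and let $T$ be the identity map from $\bR^\Lambda$ with the norm $\cE^{1/2}$ to $\ell^2(\Lambda,\mu)$. The substitution $\phi=uw$ turns $T^*T$ into $Gu^{-j}$. Hence
\[
\tr(Gu^{-j})^2=\|T\|_{S_4}^4 ,
\]
where $S_4$ is the Schatten class. Choose $n\ge0$ with $\frac12\chi^{1/2}<2^n\le\chi^{1/2}$. Let $P_k$ be the operator that averages over the dyadic cubes of side $2^k$, and write
\beq\label{haar}
T=\sum_{k=1}^nT(P_{k-1}-P_k)+TP_n .
\eeq
For a cube $Q$, let $[\,\cdot\,]_Q$ be the average over $Q$. Let $\cE_Q$ be the part of (\ref{gs}) coming from the sites and edges in $Q$.

Suppose $Q$ has side $r=2^k$. The $\ell^1$ Poincar\'e inequality on $Q$ and the Cauchy--Schwarz inequality give
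\[
\max_Q|(P_{k-1}-P_k)w|\le Cr^{-2}\sum_{\{x,y\}\subset Q}|w_x-w_y|\le C\big(r^{-1}[u^{-2}]_Q\,\cE_Q(w)\big)^{1/2}.
\]
Therefore
\[
\sum_Q\mu\,|(P_{k-1}-P_k)w|^2\le b_Q\,\cE_Q(w),\qquad b_Q=Cr^2[\mu]_Q[u^{-2}]_Q .
\]
The forms $\cE_Q$ of the cubes of side $r$ add up to at most $\cE$. So $T(P_{k-1}-P_k)$ is a contraction followed by an orthogonal direct sum of operators, one for each $Q$, of rank at most $8$ and squared norm at most $b_Q$. By (\ref{ubound}), $\E b_Q^2\le Cr^4\chi^{-2j+\theta}$. It follows that
\[
\E\|T(P_{k-1}-P_k)\|_{S_4}^4\le8\sum_Q\E b_Q^2\le C|\Lambda|\,2^k\chi^{-2j+\theta}.
\]

For a cube of side $2^n$ we use the second sum in (\ref{gs}), which gives
\[
\sum_Q\mu\,|P_nw|^2\le[\mu]_Q[u^{-1}]_Q\,\cE_Q(w).
\]
In the same way as before, $\E\|TP_n\|_{S_4}^4\le C|\Lambda|\,2^{-3n}\chi^{2-2j+\theta}$. The triangle inequality for the norm $(\E\|\cdot\|_{S_4}^4)^{1/4}$, applied to (\ref{haar}), proves (\ref{bub1}).

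If $\chi_\lambda\ge1$, then (\ref{bub2}) follows from (\ref{bub1}) and $\chi_\lambda\le1/\lambda$. If $\chi_\lambda<1$, it follows from (\ref{ubound}) and $\tr G_\lambda^2\le\sum_xu_\lambda(x)^2$, which holds because $G_\lambda$ has positive entries. \qed

\section{Proof of Proposition \ref{twopoint}}\label{appB}

We need the Combes--Thomas estimate \cite{CT}: for $V\in\Omega$ and $0<\lambda\le1$,
\beq\label{CTe}
(G_\lambda^k)_{0y}\le(2/\lambda)^k\,e^{-c\sqrt\lambda\,|y|},\qquad k=1,2 .
\eeq
To see it, conjugate $H+\lambda$ by $e^{b|y|}$ with $b=c\sqrt\lambda$. The symmetric part changes by a matrix of norm at most $6(\cosh b-1)\le\lambda/2$. So the inverse of the conjugated matrix has norm at most $2/\lambda$.

\emph{Upper bound.} By positive definiteness and translation invariance, $\E(G_t^2)_{0x}\le|\Lambda|^{-1}\E\tr G_t^2$. Thus (\ref{bub2}) and (\ref{CTe}) give, for $0<\lambda\le1$,
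\[
g(x)=\int_0^\lambda\E(G_t^2)_{0x}\,dt+g_\lambda(x)\le C\lambda^{1/2-\theta}+\frac2\lambda\,e^{-c\sqrt\lambda\,|x|}.
\]
The choice $\lambda=1$ gives $g(0)\le C$. For $x\ne0$, the choice $\lambda=|x|^{-2+2/N}$ gives (\ref{upper}).

\emph{Lower bound.} Let $\chi^{-1}\le\lambda\le c_N$. Write $\Gamma=G_\lambda$, and write $u$ for $u_\lambda$. By Proposition \ref{umom},
\beq\label{uinv}
\|u_0^{-1}\|_2\le C\lambda^{1-\theta}.
\eeq
Consider the vectors $\Phi_y=\Gamma^2\delta_y/u_y$ in $\ell^2(\Lambda)$, whose norm we denote by $\|\cdot\|$. We show that, with probability at least $\frac12$, $\Phi_0$ is large and $\Phi_x$ is close to it.

Apply (\ref{gs}) for $H+\lambda$ to $w=\Gamma^2\delta_k/u$, and sum over the sites $k$. This gives
\[
\sum_{\{y,y'\}}u_yu_{y'}\|\Phi_y-\Phi_{y'}\|^2\le\tr\Gamma^3\le\lambda^{-1}\tr\Gamma^2 .
\]
By translation invariance and (\ref{bub2}), each term on the left has expectation at most $C\lambda^{-3/2-\theta}$. We use the Cauchy--Schwarz inequality with (\ref{uinv}), and sum along a shortest path:
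\beq\label{close}
\E\|\Phi_x-\Phi_0\|\le C|x|\lambda^{1/4-\theta}.
\eeq
Also $\E(\Gamma u^{-1})_0=|\Lambda|^{-1}\E(\Gamma\one,u^{-1})=1$. By Markov's inequality, the bounds
\beq\label{event}
u_0,\,u_x\ge c\lambda^{-1+\theta},\qquad(\Gamma u^{-1})_0\le10,\qquad\|\Phi_x-\Phi_0\|\le C|x|\lambda^{1/4-\theta}
\eeq
hold together with probability at least $\frac12$. On this event, the Cauchy--Schwarz inequality $u_0^2\le(\Gamma u)_0(\Gamma u^{-1})_0$ shows that
\[
\sum_k\Phi_0(k)=\frac{(\Gamma u)_0}{u_0}\ge\frac{u_0}{10}.
\]
By (\ref{CTe}), the sites with $|k|>\lambda^{-1/2-1/N}$ contribute at most $1$ to this sum when $\lambda\le c_N$. There are at most $C\lambda^{-3/2-3/N}$ other sites. Hence $\|\Phi_0\|\ge c\lambda^{-1/4+\theta}$.

Now take $\lambda=c_N(1+|x|)^{-2-C/N}$, with $C$ large and $c_N$ small. The hypothesis $\chi\ge C_N(1+|x|)^3$ ensures $\lambda\ge\chi^{-1}$. On the event (\ref{event}) we then have $\|\Phi_x-\Phi_0\|\le\frac12\|\Phi_0\|$, and therefore
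\[
(\Gamma^4)_{0x}=u_0u_x\,(\Phi_0,\Phi_x)\ge c\lambda^{-5/2+\theta}.
\]
All terms of the series $G=\sum_{k\ge1}\lambda^{k-1}\Gamma^k$ have positive entries. So $g(x)\ge\lambda^3\,\E(\Gamma^4)_{0x}\ge c\lambda^{1/2+\theta}$, which is (\ref{lower}). \qed

\end{document}
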